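\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\CC}{\mathscr C}
\newcommand{\sL}{\mathsf L}
\newcommand{\hy}{\hat y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Cluster algebras and quantum toroidal $\mathfrak{gl}_1$]{Cluster algebras and finite type modules for quantum toroidal $\mathfrak{gl}_1$}
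\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feigin, Jimbo, Miwa and Mukhin attached a cluster algebra $\A$ to the finite type modules over the Borel subalgebra of quantum toroidal $\mathfrak{gl}_1$, and conjectured that every cluster variable is the class of a prime real simple module. We prove this, and show that all cluster monomials are classes of real simple modules.

We also identify the Grothendieck ring with the upper cluster algebra of $\A$. Its basis of simple modules is indexed by lattice honeycombs. A hexagonal honeycomb shows that this ring is not generated by real modules. Hence the category is not a monoidal categorification of any cluster algebra, and a second conjecture of the same authors, on generators of the ring, is false.

\medskip\noindent\textbf{Keywords:} Quantum toroidal algebras, category $\mathcal O$, cluster algebras, honeycombs.
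\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many identities in Grothendieck rings of quantum affine algebras, such as $T$-systems and Baxter's relations, are exchange relations in a cluster algebra \cite{HL1,HL2,HL3}. For finite-dimensional modules, the resulting cluster monomials are now known to be classes of simple objects \cite{Q,KKOP}. Much less is known for quantum toroidal algebras, whose categories $\mathcal O$ have no duals.

Let $\E$ be the quantum toroidal $\mathfrak{gl}_1$ algebra, with generic parameters $q_1q_2q_3=1$, and let $\mathcal B^\perp$ be its Borel subalgebra. In their derivation of the Bethe ansatz equations, Feigin, Jimbo, Miwa and Mukhin \cite{FJMM1} introduced the $\mathcal B^\perp$-modules of \emph{finite type}, that is, with finitely many $\ell$-weights. Their basic examples are the modules $M^+(a)$ and $N^+_{i,j,k}(a)$, for $a\in\C^\times$. Up to degree shifts, these satisfy
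\[
[N^+_{1,1,1}(a)]\,[M^+(a)]=\prod_{s=1}^3[M^+(aq_s^{-1})]+\prod_{s=1}^3[M^+(aq_s)].
\]
Let $\Gamma\simeq\Z^2$ be the group generated by $q_1,q_2,q_3$. For $a\in\Gamma$, this identity is an exchange relation for the triangular lattice quiver with vertex set $\Gamma$ and arrows $a\to aq_s$. Denote by $\A\subseteq\U$ the cluster algebra and the upper cluster algebra of this quiver.\footnote{The quiver of \cite{FJMM1} repeats the initial variables. As in \cite[Remark 6.1]{S}, we keep one vertex for each of them.} Denote by $\CC$ the category of finite length, finite type modules with spectral parameters in $\Gamma$, and by $K(\CC)$ its Grothendieck ring, in which one-dimensional modules are identified with $1$.

\begin{question}
How are $\A$ and its cluster monomials related to $K(\CC)$ and its simple classes?
\end{question}

A simple module is \emph{real} if its tensor square is simple, and \emph{prime} if it is not one-dimensional and has no non-trivial tensor factorization. Conjecture 4.22(ii) of \cite{FJMM1} predicts that every cluster variable is the class of a prime real simple module. Our first main result proves this.

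\begin{thm}[Theorem \ref{thm:monomials}]\label{thm:A}
Every cluster monomial of $\A$ is the class of a real simple object of $\CC$, and every cluster variable is the class of a prime one.
\end{thm}

To describe the whole ring, we need to know its simple classes. Up to one-dimensional factors, the simple objects of category $\mathcal O$ are modules $L(g)$ indexed by finitely supported functions $g:\C^\times\to\Z$, which record the zeros and poles of the highest $\ell$-weight.

\begin{defn}\label{def:honey}
The function $g$ is a \emph{honeycomb} if
\[
m^g_s(a):=\sum_{k\ge0}g(aq_s^{-k})\ge0\qquad\text{for all }a\in\C^\times\text{ and }s\in\{1,2,3\}.
\]
\end{defn}

\begin{thm}[Theorems \ref{thm:class} and \ref{thm:ring}]\label{thm:B}
The module $L(g)$ is of finite type if and only if $g$ is a honeycomb, and $q$-characters induce a ring isomorphism $K(\CC)\simeq\U$.
\end{thm}

Two further statements have been conjectured. One is that the $N^+_{i,j,k}(a)$ and $M^+(a)$ topologically generate the completed Grothendieck ring of finite type modules \cite[Conjecture 4.19]{FJMM1}. The other is Silberberg's reformulation \cite[Conjecture 1.2]{S} of the cluster conjecture: $\CC$ should be a monoidal categorification of a cluster algebra. This means that its Grothendieck ring is a cluster algebra whose cluster monomials are simple classes. Both statements are false.

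\begin{thm}[Theorem \ref{thm:counter}]\label{thm:C}
The ring $K(\CC)$ is not generated by classes of real simple modules. In particular $\A\neq\U$, and $\CC$ is not a monoidal categorification of any cluster algebra. Moreover, \cite[Conjecture 4.19]{FJMM1} fails.
\end{thm}

We do not settle the converse prediction, \cite[Conjecture 4.22(iii)]{FJMM1}, that prime real simple modules are cluster variables. We show in Theorem \ref{thm:reach} that its version for cluster monomials is equivalent to the corresponding conjecture of Hernandez and Leclerc in type A.

The closest earlier work is \cite{S}. It gives a necessary condition for finite type and a monoidal categorification of a cluster algebra of type $A_\infty$ by a subcategory of $\CC$. The results above concern the whole category and all mutation sequences.

The main ingredient is that $\ell$-weight multiplicities are \emph{local}: each is the rank of a residue pairing that sees only a finite subquiver and the values of $g$ on it. Residue descriptions of simple modules are due to Negu\c t \cite{N1,N2}, and their behaviour under coverings of quivers is studied in \cite{NW}. We prove the version that we need. Locality lets us compare $L(g)$ with modules over $U_q(L\mathfrak{sl}_{N+1})$ for all large $N$. (Restriction to subquivers is also used to transfer results between ranks in \cite{FQ}.) It also lets us multiply a highest $\ell$-weight by a polynomial in order to remove unwanted $\ell$-weights, a technique found in \cite[Proposition 6.9]{FJMM2} and in Pinet's construction of inflations \cite{P}.

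Section \ref{sec:rep} recalls the necessary representation theory and proves locality. Section \ref{sec:cluster} proves the three theorems. Section \ref{sec:concl} discusses the converse prediction.

\section{Representation theory of quantum toroidal $\mathfrak{gl}_1$}\label{sec:rep}

This section collects the results that we quote and derives a formula for multiplicities. We assume that $q_1^iq_2^jq_3^k=1$ only when $i=j=k$. The map
\[
c=(c_1,c_2,c_3):\ q_1^iq_2^jq_3^k\longmapsto(j-k,\ k-i,\ i-j)
\]
identifies $\Gamma$ with the integer triples of sum zero. An \emph{$s$-line} is a coset of $q_s^\Z$ in $\C^\times$. The coordinate $c_s$ is constant on each $s$-line in $\Gamma$. We regard $\C^\times$ as a quiver with arrows $a\to aq_s$, and its subsets as full subquivers.

Integer-valued functions $g,p,d$ on a quiver are always finitely supported. We write $|g|=\sum_ag(a)$, and $[a]$ for the indicator function of $a$.

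\subsection{The category $\mathcal O$ and $q$-characters}

We use the category $\mathcal O=\mathcal O_{\mathcal B^\perp}$ of \cite[Section 3]{FJMM1}. Its objects are $\Z$-graded and bounded above, with finite-dimensional components. The $\ell$-weights of an object $V$ are the generalized eigenvalues $\Psi$ of the current $\psi^+(z)$, and $\chi_q(V)=\sum_{\Psi,n}\dim V_{\Psi,-n}\,\Psi\,t^n$. Put
\[
X_a=1-a/z,\qquad X^g=\prod_aX_a^{g(a)},\qquad \hy_a=\prod_{s=1}^3\frac{X_{aq_s}}{X_{aq_s^{-1}}},\qquad\chi_0=\prod_{j\ge1}(1-t^j)^{-j}.
\]
Inside $q$-characters, the $X_a$ are treated as independent variables. The monomials $\hy_a$ are then algebraically independent.

\begin{thm}[{\cite[Sections 3--4]{FJMM1}; see also \cite[Section 2]{S}}]\label{thm:FJMM}\leavevmode
\begin{itemize}
\item[(i)] Up to a one-dimensional tensor factor, the simple objects of $\mathcal O$ are the modules $L(g)$ of highest $\ell$-weight $X^g$. If $|g|=0$, then $L(g)$ is, up to such a factor, the restriction of a simple highest $\ell$-weight $\E$-module.
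\item[(ii)] The map $\chi_q$ is an injective ring morphism, and $L(g+g')$ is a subquotient of $L(g)\otimes L(g')$.
\item[(iii)] We have $\chi_q(L(g))=X^gF_g(t\hy)\,\chi_0^{\max(|g|,0)}$. Here $F_g\in\N[[y_a]]_{a\in\C^\times}$ has constant term $1$, and involves only variables $y_a$ with $a\in b\Gamma$ for some $b$ with $g(b)<0$.
\item[(iv)] Let $\{s,s',s''\}=\{1,2,3\}$. For the Fock module, $g=[aq_s^{-1}]-[a]$, we have
\[
F_g=\sum_{\lambda\text{ a partition}}\ \prod_{(i,j)\in\lambda}y_{aq_{s'}^{1-i}q_{s''}^{1-j}}.
\]
\end{itemize}
\end{thm}

Part (iii) combines \cite[Corollary 3.7 and Lemma 4.16]{FJMM1}, and is stated in this form in \cite[Lemma 2.11]{S}. It shows that $L(g)$ is of finite type exactly when $F_g$ is a polynomial. We set
\[
\sL_g=X^gF_g(\hy).
\]
The modules of the introduction are $M^+(a)=L([a])$ and, up to the order of the indices, $N^+_{i,j,k}(a)=L([aq_1^{-i}]+[aq_2^{-j}]+[aq_3^{-k}]-[a])$.

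Comparing coefficients of $X^{g+g'}\hy^dt^{|d|}$ in (ii) gives the coefficientwise inequality
\begin{equation}\label{eq:sub}
F_{g+g'}\le F_gF_{g'}.
\end{equation}
For $S\subseteq\C^\times$, let $F_g|_S$ be obtained from $F_g$ by setting $y_a=0$ for $a\notin S$.

\subsection{Multiplicities and residues}

Let $Q$ be a quiver without loops or multiple arrows. Fix $g:Q_0\to\Z$ and $d:Q_0\to\N$, and put $n=|d|$. For points $\bu=(a,u)$ and $\bu'=(a',u')$ of $Q_0\times\C$, set
\[
\zeta_0(\bu,\bu')=\begin{cases}u-u'&\text{if }a\to a',\\(u-u')^{-1}&\text{if }a=a',\\1&\text{otherwise.}\end{cases}
\]
A \emph{word of content $d$} is a sequence $\mathbf a=(a_1,\dots,a_n)$ with $\sum_k[a_k]=d$. Let $\mathcal R_d$ be the space of families $\xi=(\xi_{\mathbf a})$, indexed by these words, of rational functions of $u_1,\dots,u_n$ that are regular at $0$. We view $\xi$ as a function of the points $\bu_k=(a_k,u_k)$, and write $\Sym$ for the sum over all permutations of these points.

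\begin{defn}
Let $\rho_g(d)$ be the rank of the bilinear form on $\mathcal R_d$ given by
\begin{equation}\label{eq:form}
\langle\xi,\eta\rangle=\sum_{\mathbf a}\ \Res_{u_n=0}\cdots\Res_{u_1=0}\ \frac{\eta\,\prod_ku_k^{g(a_k)}}{\prod_{k<l}\zeta_0(\bu_l,\bu_k)}\ \Sym\Big(\xi\prod_{k<l}\zeta_0(\bu_k,\bu_l)\Big).
\end{equation}
\end{defn}

The iterated residue is the coefficient of $(u_1\cdots u_n)^{-1}$ in the expansion for $|u_1|\ll\dots\ll|u_n|\ll1$. Only terms of total degree $-n$ contribute. Thus the form depends on finitely many Taylor coefficients of $\xi$ and $\eta$.

We apply this to two algebras at once. Each has Drinfeld generators $e_{i,m}$, $f_{i,m}$ and commuting currents $\psi^\pm_i(z)=\sum_m\psi^\pm_{i,m}z^{-m}$, with $i$ in a finite set $I$. Write $\bz=(i,z)$ and $\bw=(j,w)$ for points of $\mathbb X=I\times\C^\times$. For $\E$, with the central element $C$ set to $1$, the set $I$ is a point and we put
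\[
\zeta(z,w)=\frac{(w-q_1z)(w-q_2z)(w-q_3z)}{w-z}.
\]
For $U_q(L\mathfrak{sl}_{N+1})$, with $q$ not a root of unity, we have $I=\{1,\dots,N\}$ and we put
\[
\zeta(\bz,\bw)=\begin{cases}(w-q^2z)/(w-z)&\text{if }j=i,\\ \pm(w-q^{-1}z)&\text{if }j=i\pm1,\\1&\text{otherwise.}\end{cases}
\]
Make $\mathbb X$ a quiver by drawing $a\to a'$ when $\zeta(a,a')=0$. For $\E$, this is our quiver $\C^\times$. Let $\varphi(\bz,\bw)=\zeta(\bw,\bz)/\zeta(\bz,\bw)$. The $\ell$-weight $\varphi(\cdot,a)$ is $\hy_a$ in the first case and the usual $A_{j,w}^{-1}$, for $a=(j,w)$, in the second. In both cases these $\ell$-weights are multiplicatively independent.

For a regular function $\xi$ on $\mathbb X$, define $f[\xi]$ by linearity, sending $z^m$ on the $i$-th component to $f_{i,m}$. Define $e[\xi]$ likewise. The defining relations of both algebras include
\begin{align}
\psi^\pm_i(z)\,f[\xi]&=f[\varphi(\bz,\cdot)\xi]\,\psi_i^\pm(z),\label{eq:psif}\\
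[e_{i,m},f_{j,m'}]&=\kappa\,\delta_{ij}\,(\psi^+_{i,m+m'}-\psi^-_{i,m+m'}),\label{eq:ef}
\end{align}
where $\kappa\neq0$ and $\varphi$ is expanded in $z^{\mp1}$. There are also Cartan elements $h_{i,\pm1}$ whose brackets with $e_{i,m}$ and $f_{i,m}$ are fixed non-zero multiples of $e_{i,m\pm1}$ and $f_{i,m\pm1}$.

\begin{prop}\label{prop:rank}
Let $V$ be a simple highest $\ell$-weight $\E$-module in category $\mathcal O$, or a simple finite-dimensional $U_q(L\mathfrak{sl}_{N+1})$-module. Let $\Psi$ be its highest $\ell$-weight and $g(a)$ the order of $\Psi$ at $a\in\mathbb X$. Then the $\ell$-weight $\Psi\prod_a\varphi(\cdot,a)^{d(a)}$ has multiplicity $\rho_g(d)$ in $V$.
\end{prop}

\begin{proof}
Let $v$ be a highest $\ell$-weight vector, and let $V_n$ be spanned by the products of $n$ generators $f_{i,m}$ applied to $v$. These spaces are finite-dimensional. By simplicity, a vector of $V_n$ killed by all products of $n$ generators $e_{i,m}$ is zero.

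Fix $n$ and $i$. The Laurent polynomials $\xi$ on the $i$-th component with $f[\xi]V_n=0$ form a subspace of finite codimension. Commuting with $h_{i,\pm1}$ shows that it is an ideal. Hence $f[\xi]|_{V_n}$ depends only on finitely many jets of $\xi$ at finitely many points, and the same holds for $e[\xi]$. By interpolation, both operators are defined when $\xi$ is a rational germ, regular at a point $a$, and is declared to be zero near all other points. We then say that $\xi$ is \emph{supported at $a$}.

Induction on $n$ using \eqref{eq:psif} gives two facts. First, $\psi_i^\pm(z)$ act on $V_n$ as the expansions of one rational function $\psi(\bz)$. Second, the $\ell$-weight space in the statement is spanned by the vectors $f[\xi_n]\cdots f[\xi_1]v$, where the supports of $\xi_1,\dots,\xi_n$ form a word of content $d$.

For $\eta$ supported at $a$, relation \eqref{eq:ef} becomes $[e[\eta],f[\xi]]=\kappa\Res_{\bz=a}z^{-1}\eta\xi\psi$. Therefore $e[\eta]f[\xi_n]\cdots f[\xi_1]v$ equals
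\[
\kappa\sum_k\Res_{\bz=a}\frac{(\eta\xi_k\Psi)(\bz)}{z}\,f[\xi_n]\cdots f[\xi_{k+1}]\,f[\varphi(\bz,\cdot)\xi_{k-1}]\cdots f[\varphi(\bz,\cdot)\xi_1]\,v.
\]
Iterate this with $\eta_k$ supported at $a_k$. We find that $e[\eta_1]\cdots e[\eta_n]f[\xi_n]\cdots f[\xi_1]v$ is $\kappa^nv$ times
\begin{equation}\label{eq:gram}
\Res_{\bz_n=a_n}\cdots\Res_{\bz_1=a_1}\ \sum_{\sigma\in\mathfrak S_n}\ \prod_k\frac{(\eta_k\xi_{\sigma(k)}\Psi)(\bz_k)}{z_k}\prod_{k<l,\ \sigma(k)<\sigma(l)}\varphi(\bz_l,\bz_k).
\end{equation}
This vanishes unless $(a_1,\dots,a_n)$ has content $d$. The multiplicity is therefore the rank of the pairing \eqref{eq:gram}. The last product in it equals
\[
\prod_{\sigma(k)<\sigma(l)}\zeta(\bz_k,\bz_l)\Big/\prod_{k<l}\zeta(\bz_l,\bz_k).
\]
So \eqref{eq:gram} has the shape \eqref{eq:form}, with $\zeta$ in place of $\zeta_0$ and $\Psi/z$ in place of $u^g$.

Near each point $a=(i,z_0)$, use the coordinate $z=z_0(1+u)$. Then $\zeta/\zeta_0$ and $\Psi/(zu^{g(a)})$ are invertible germs. Absorbing them into $\xi$ and $\eta$ does not change the rank. Finally, products of one-variable germs span all jets, so the rank is $\rho_g(d)$.
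\end{proof}

\begin{cor}[Locality]\label{cor:local}
For every $g:\C^\times\to\Z$, we have $F_g=\sum_d\rho_g(d)y^d$. In particular, $F_g|_S$ depends only on the quiver $S$ and on $g|_S$.
\end{cor}

\begin{proof}
Fix $d$, choose $b$ such that $b\Gamma$ misses the support of $d$, and put $g'=g-|g|[b]$. The series $F_{\pm|g|[b]}$ involve only variables indexed by $b\Gamma$. Applying \eqref{eq:sub} in both directions shows that $y^d$ has the same coefficient in $F_g$ and in $F_{g'}$. Since $|g'|=0$, Proposition \ref{prop:rank} identifies this coefficient with $\rho_{g'}(d)=\rho_g(d)$.
\end{proof}

\subsection{Cluster algebras and comparison with type A}

The algebra $\A$ is generated over $\Z$ by the cluster variables obtained from the seed $((X_a)_{a\in\Gamma},\Gamma)$ by finite sequences of mutations. The algebra $\U$ is the intersection of the Laurent polynomial rings of all these seeds. It contains $\A$ by the Laurent phenomenon \cite{FZ1}. By \cite{FZ4,DWZ}, every cluster monomial has the form
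\begin{equation}\label{eq:sep}
X^g\,\Phi(\hy),
\end{equation}
where $g$ is its $g$-vector and $\Phi$ is a polynomial with constant term $1$ in the variables indexed by the mutated vertices.

A \emph{window} is a subset of the form
\[
\Lambda=\{a\in\Gamma\mid i_0<c_1(a)\le i_0+N,\ \ c_3(a)-c_2(a)<r_0\}.
\]
Every finite subset of $\Gamma$ lies in a window. For $a\in\Lambda$, put $i=c_1(a)-i_0$ and $r=c_3(a)-c_2(a)-r_0$. Multiplication by $q_1$, $q_2$, $q_3$ changes $(i,r)$ by $(0,2)$, $(1,-1)$, $(-1,-1)$ respectively. Hence $a\mapsto(i,q^r)$ identifies $\Lambda$ with a full subquiver of the quiver $\mathbb X$ of $U_q(L\mathfrak{sl}_{N+1})$. It is the semi-infinite quiver of \cite{HL2}.

As usual, let $Y_{i,w}$ be the $\ell$-weight whose $i$-th component is $q(1-q^{-1}w/z)/(1-qw/z)$ and whose other components are $1$. Set
\[
Y_a=Y_{i,q^{r+1}},\qquad Z_a=\prod_{k\ge0,\ aq_1^k\in\Lambda}Y_{aq_1^k}\qquad(a\in\Lambda).
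\]
Let $\A_\Lambda$ be the cluster algebra of the seed $((Z_a),\Lambda)$. Let $\pi_\Lambda$ send $X_a$ to $Z_a$ for $a\in\Lambda$, and to $1$ otherwise. This specialization commutes with mutations at vertices of $\Lambda$, and $\pi_\Lambda(\hy_a)=A^{-1}_{i,q^r}$ for $a\in\Lambda$.

Let $\CC_\Lambda$ be the category of finite-dimensional $U_q(L\mathfrak{sl}_{N+1})$-modules whose composition factors have highest $\ell$-weights that are products of the $Y_a$. It is denoted $\CC^-$ in \cite{HL2}. The \emph{truncated $q$-character} $\chi_q^-$ of a simple object keeps the terms obtained from the highest one by multiplying by monomials $\pi_\Lambda(\hy_a)$ with $a\in\Lambda$.

\begin{thm}[{\cite[Theorem 5.1]{HL2}, \cite{Q,KKOP}}]\label{thm:typeA}
The map $\chi_q^-$ is a ring isomorphism $K_0(\CC_\Lambda)\simeq\A_\Lambda$. Every cluster monomial of $\A_\Lambda$ is the image of a simple class.
\end{thm}

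For $g$ supported on $\Lambda$, we have $Z^g=\prod_{a\in\Lambda}Y_a^{m_1^g(a)}$. This $\ell$-weight has order $m_1^g(a)-m_1^g(aq_1^{-1})=g(a)$ at $a\in\Lambda$. The simple objects of $\CC_\Lambda$ are thus the modules $V(g)$ of highest $\ell$-weight $Z^g$ with $m^g_1\ge0$. Proposition \ref{prop:rank} and Corollary \ref{cor:local} give
\begin{equation}\label{eq:compare}
\chi_q^-(V(g))=\pi_\Lambda\big(X^g\,F_g|_\Lambda(\hy)\big).
\end{equation}

\section{The cluster structure on finite type modules}\label{sec:cluster}

We first relate honeycombs to $\U$ (Subsection \ref{ss:honey}) and classify the simple modules of finite type (Subsection \ref{ss:class}). We then treat cluster monomials and the Grothendieck ring (Subsection \ref{ss:main}), and end with the counterexample (Subsection \ref{ss:hex}).

\subsection{Honeycombs and the upper cluster algebra}\label{ss:honey}

The \emph{boundary} of $g$, or of $X^g$, is the function on lines given by $\partial g(\mathfrak l)=\sum_{a\in\mathfrak l}g(a)$. A honeycomb has non-negative boundary, and so $|g|\ge0$. Since $q_1q_2q_3=1$, each $\hy_a$ has boundary zero. Therefore all monomials of $\sL_g$ have boundary $\partial g$. Sums of honeycombs are honeycombs, as are their restrictions to cosets of $\Gamma$.

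\begin{lem}\label{lem:finite}
There are finitely many honeycombs supported on $\Gamma$ with a given boundary. The only one with boundary zero is $0$.
\end{lem}

\begin{proof}
Let $g\neq0$ be such a honeycomb. Multiplication by $q_3^{-1}$ increases $c_1$, and
\begin{equation}\label{eq:lower}
g(a)\ge-\sum_{k\ge1}g(aq_3^{-k}).
\end{equation}
Among the $1$-lines meeting the support of $g$, take the one with largest $c_1$. By \eqref{eq:lower}, $g\ge0$ on this line, so $\partial g$ is positive there. Hence $c_1$ is bounded above on the support in terms of $\partial g$. By cyclic symmetry so are $c_2$ and $c_3$, and the support lies in a fixed finite triangle.

Now go through the $1$-lines of this triangle by decreasing $c_1$. On each line, the sum of the values of $g$ is prescribed, and \eqref{eq:lower} bounds each value below in terms of the preceding lines. This leaves finitely many choices at each step.
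\end{proof}

Order monomials by $X^g\hy^d\preceq X^g$ for $d\ge0$. The next proof follows the pattern of familiar arguments on screening operators and upper bounds \cite{FM,BFZ}.

\begin{lem}\label{lem:max}
If $X^g$ is a maximal monomial of an element of $\U$, then $g$ is a honeycomb.
\end{lem}

\begin{proof}
Fix a line $\mathfrak l=\{aq_s^k\}_{k\in\Z}$ in $\Gamma$ and index its points by $k$. Let $R$ be the Laurent polynomial ring in the variables off $\mathfrak l$. Then $\hy_k=M_kX_{k+1}/X_{k-1}$ with $M_k$ a monomial of $R$. Let $\U_{\mathfrak l}$ be the subring of $R[X_k^{\pm1}]_{k\in\Z}$ in which the coefficient of $X_k^{-j}$ is divisible by $(1+\hy_k)^j$, for all $k$ and all $j>0$. Mutating once at $k$ shows that $\U\subseteq\U_{\mathfrak l}$.

Order the exponents $\gamma=(\gamma_k)$ of the variables $X_k$ lexicographically, smaller indices being more significant. Call $\gamma$ \emph{dominant} if all its partial sums $m_l=\sum_{k\le l}\gamma_k$ are non-negative.

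\emph{Step 1: the leading exponent $\gamma$ of any non-zero $H\in\U_{\mathfrak l}$ is dominant.} Suppose that $m_l<0$, and let $\tau_k$ be the exponent of $\hy_k$. Starting from $d_{l+1}=0$, we construct integers $d_k\ge\max(0,d_{k+1}-\gamma_k)$, for $k\le l$, such that
\[
\gamma^{(k)}=\gamma+d_k\tau_k+\dots+d_l\tau_l
\]
occurs in $H$. The $k$-th entry of $\gamma^{(k+1)}$ is $-j$, where $j=d_{k+1}-\gamma_k$. If $j\le0$, take $d_k=0$. Otherwise, the part of $H$ with exponents in $\gamma^{(k+1)}+\Z\tau_k$ is a non-zero multiple of $(1+\hy_k)^j$. No exponent $\gamma^{(k+1)}-i\tau_k$ with $i>0$ occurs, as it would exceed $\gamma$. So $\gamma^{(k+1)}+d_k\tau_k$ occurs for some $d_k\ge j$.

For all $k\ll0$ we get $d_k\ge-m_l>0$. Then $H$ has infinitely many terms, which is absurd.

\emph{Step 2.} Let $H\in\U$, and choose $k_0<k_1$ such that $H$ lies in
\[
R'=R[X_{k_0}^{\pm1},\dots,X_{k_1-1}^{\pm1},X_{k_1}].
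\]
For dominant $\gamma$ with $X^\gamma\in R'$, put
\[
E_\gamma=X_{k_1-1}^{m_{k_1-1}}X_{k_1}^{\gamma_{k_1}}\prod_{k_0<k<k_1}\Big(\frac{X_{k-1}+M_kX_{k+1}}{X_k}\Big)^{m_{k-1}}=X^\gamma\prod_{k_0<k<k_1}(1+\hy_k)^{m_{k-1}}.
\]
This element lies in $R'\cap\U_{\mathfrak l}$ and has leading exponent $\gamma$. These exponents are well ordered, since their order is the lexicographic order on the non-negative tuples $(m_{k_0},\dots,m_{k_1})$. By Step 1, removing leading terms writes $H$ as a finite $R$-linear combination of the $E_\gamma$.

Expanding the coefficients, we obtain $H=\sum_{g'}n_{g'}X^{g'}\Phi_{g'}(\hy)$. Here $n_{g'}\ne0$, each $\Phi_{g'}$ is a polynomial with constant term $1$, and the $g'$ are distinct and dominant on $\mathfrak l$. The maximal monomials of $H$ are the maximal ones among these $X^{g'}$. So $g$ is dominant on $\mathfrak l$, and $\mathfrak l$ was arbitrary.
\end{proof}

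\begin{lem}\label{lem:monomial}
If an element of $\U$ or of $\A_\Lambda$ is a Laurent monomial in some cluster, then it is a cluster monomial.
\end{lem}

\begin{proof}
If a variable had a negative exponent, mutating it would put its exchange binomial in a denominator. This binomial is not a unit in the Laurent polynomial ring of the new cluster.
\end{proof}

\subsection{Simple modules of finite type}\label{ss:class}

\begin{prop}\label{prop:inU}
If $g$ is supported on $\Gamma$ and $L(g)$ is of finite type, then $\sL_g\in\U$.
\end{prop}

\begin{proof}
Fix a finite sequence of mutations. Let $S\subset\Gamma$ be a finite set containing the mutated vertices and the indices of the variables of $F_g$. Choose $p\ge0$, supported on $\Gamma\setminus S$, with $m_1^{g+p}\ge0$. It suffices to place a large value far back on each $1$-line meeting the support of $g$.

Since $F_p=1$, inequality \eqref{eq:sub} gives $F_{g+p}\le F_g$. Locality gives $F_{g+p}|_S=F_g|_S=F_g$. Hence $\sL_{g+p}=X^p\sL_g$.

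Take a window $\Lambda$ containing $S$, its neighbours and the support of $g+p$. On $\sL_{g+p}$ and on the mutated cluster variables, $\pi_\Lambda$ only renames the variables. By \eqref{eq:compare} and Theorem \ref{thm:typeA}, $\pi_\Lambda(\sL_{g+p})$ lies in $\A_\Lambda$. So $\sL_{g+p}$ is a Laurent polynomial in the mutated cluster. As $X^p$ is a monomial in this cluster, so is $\sL_g$.
\end{proof}

\begin{thm}\label{thm:class}
The module $L(g)$ is of finite type if and only if $g$ is a honeycomb.
\end{thm}

\begin{proof}
Suppose that $F_g$ is a polynomial, and let $g'$ be the restriction of $g$ to a coset $b\Gamma$. By locality, $F_{g'}=F_g|_{b\Gamma}$ is a polynomial, and we may translate so that $b=1$. Proposition \ref{prop:inU} and Lemma \ref{lem:max} show that $g'$ is a honeycomb. This holds for each coset, so $g$ is a honeycomb.

Conversely, let $g$ be a honeycomb and fix $s$. On an $s$-line, take a point $b$ beyond the support of $g$. The restriction of $g$ to this line is
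\[
m_s^g(b)\,[b]+\sum_{k\ge1}m^g_s(bq_s^{-k})\big([bq_s^{-k}]-[bq_s^{1-k}]\big).
\]
By \eqref{eq:sub}, $F_g$ is bounded by a finite product of the series of Theorem \ref{thm:FJMM}(iv), for this value of $s$. Each such series has degree at most one in every variable. So $F_g$ has bounded degree in every variable.

Only finitely many cosets of $\Gamma$ are involved, and we identify each with $\Gamma$. Read indices modulo $3$. Neither $q_{s+1}^{-1}$ nor $q_{s+2}^{-1}$ increases $c_{s+1}$. Hence $c_{s+1}(a)$ is bounded above on the set of $a$ such that $y_a$ occurs in $F_g$. This holds for all three values of $s$, and $c_1+c_2+c_3=0$, so the set is finite. Thus $F_g$ is a polynomial.
\end{proof}

\begin{rem}
Let $g$ be a honeycomb on $\Gamma$, and give the edge $a\to aq_s$ the multiplicity $m_s^g(a)$. The difference $m_s^g(a)-m_s^g(aq_s^{-1})=g(a)$ does not depend on $s$. This is the zero-tension condition of Knutson and Tao, and we obtain exactly their lattice honeycombs. List the boundary lines of $g$, with multiplicity, by their coordinates $c_1$, $c_2$, $c_3$. This gives dominant weights $\lambda,\mu,\nu$ of $GL_{|g|}$. By \cite{KT}, the number of finite type modules $L(g)$ with this boundary is $\dim(V_\lambda\otimes V_\mu\otimes V_\nu)^{GL_{|g|}}$.
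\end{rem}

\subsection{Cluster monomials and the Grothendieck ring}\label{ss:main}

Let $g,g'$ be honeycombs. The $q$-character of $L(g)\otimes L(g')$ and those of all its composition factors contain the same factor $\chi_0^{|g|+|g'|}$. After dividing by it, we have Laurent polynomials with non-negative coefficients. So the tensor product has finite length, and $[L(g)]\mapsto\sL_g$ defines a ring morphism on $K(\CC)$, as in \cite[Proposition 3.6 and Corollary 3.7]{S}. It is injective because the $\sL_g$ have distinct greatest monomials. We identify $K(\CC)$ with its image.

\begin{thm}\label{thm:ring}
We have $K(\CC)=\U$.
\end{thm}

\begin{proof}
One inclusion is Proposition \ref{prop:inU}. For the other, take $H\in\U$. Let $\mathcal H$ be the set of honeycombs on $\Gamma$ having the same boundary as some monomial of $H$. It is finite by Lemma \ref{lem:finite}.

The coefficients of $X^{g'}$ in $\sL_g$, for $g,g'\in\mathcal H$, form a unitriangular matrix. So there are integers $n_g$ such that $H'=H-\sum_{g\in\mathcal H}n_g\sL_g$ contains no $X^{g'}$ with $g'\in\mathcal H$. By Theorem \ref{thm:class} and Proposition \ref{prop:inU}, $H'\in\U$. If $H'$ were non-zero, Lemma \ref{lem:max} would put the exponent of any maximal monomial of $H'$ in $\mathcal H$. Hence $H'=0$.
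\end{proof}

\begin{thm}\label{thm:monomials}
Let $x$ be a cluster monomial of $\A$ with $g$-vector $g$. Then $L(g)$ is a real simple object of $\CC$ and $x=\sL_g$. If $x$ is a cluster variable, then $L(g)$ is prime.
\end{thm}

\begin{proof}
Write $x=X^g\Phi(\hy)$ as in \eqref{eq:sep}. Let $\Lambda$ be any window containing the mutated vertices and the support of $g$. Then $\pi_\Lambda(x)$ is a cluster monomial of $\A_\Lambda$. By Theorem \ref{thm:typeA}, it equals $\chi_q^-(V(g'))$ for some $g'$.

The monomials $\pi_\Lambda(\hy_a)$, for $a\in\Lambda$, are algebraically independent, and both $\Phi$ and $F_{g'}$ have constant term $1$. So \eqref{eq:compare} gives $g'=g$ and $F_g|_\Lambda=\Phi$. Since $\Lambda$ can be chosen to contain any finite subset of $\Gamma$, we conclude that $F_g=\Phi$. Thus $L(g)$ is of finite type and $x=\sL_g$.

Applying this to $x^2$ gives $\sL_g^2=\sL_{2g}$, so $L(g)$ is real.

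Finally, suppose that $x$ is a cluster variable and $x=\sL_{g_1}\sL_{g_2}$. Both factors are units in the Laurent polynomial ring of a cluster containing $x$. By Lemma \ref{lem:monomial}, their exponents are non-negative. So one factor is constant, and $g_1=0$ or $g_2=0$.
\end{proof}

\subsection{A module outside the cluster algebra}\label{ss:hex}

Consider the following nine points of $\Gamma$, given by their coordinates $c$:
\[
\begin{array}{lll}
\alpha_1=(1,-3,2),&\alpha_2=(3,-1,-2),&\alpha_3=(-3,2,1),\\
\beta_1=(0,2,-2),&\beta_2=(-3,1,2),&\beta_3=(3,-3,0),\\
\omega_1=(0,5,-5),&\omega_2=(-5,1,4),&\omega_3=(4,-4,0).
\end{array}
\]
Put $\theta=\sum_s([\alpha_s]+[\omega_s]-[\beta_s])$. We have
\begin{equation}\label{eq:hex}
\begin{aligned}
\beta_1&=\omega_1q_1^3=\alpha_3q_2^3=\alpha_2q_3^3,\\
\beta_2&=\alpha_3q_1=\omega_2q_2^2=\alpha_1q_3^4,\\
\beta_3&=\alpha_2q_1^2=\alpha_1q_2^2=\omega_3q_3.
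\end{aligned}
\end{equation}
In each direction, the three negative points of $\theta$ are thus preceded by three distinct positive points. So $\theta$ is a honeycomb, with $|\theta|=3$. Its boundary lines are
\begin{equation}\label{eq:bdry}
c_1\in\{4,1,-5\},\qquad c_2\in\{5,-1,-4\},\qquad c_3\in\{4,1,-5\}.
\end{equation}

\begin{lem}\label{lem:indec}
The boundary $\partial\theta$ is not the sum of the boundaries of two non-zero honeycombs.
\end{lem}

\begin{proof}
Suppose that it is. By Lemma \ref{lem:finite}, applied to each coset, both honeycombs are supported on $\Gamma$ and one of them, say $g$, has $|g|=1$. Its boundary consists of one line from each set in \eqref{eq:bdry}. The coordinates of these three lines add up to $\sum_ag(a)(c_1+c_2+c_3)(a)=0$. But every such sum is congruent to $1$ modulo $3$.
\end{proof}

\begin{lem}\label{lem:imag}
The module $L(\theta)$ is not real.
\end{lem}

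\begin{proof}
Let $\delta$ be the indicator function of the $15$ lattice points on the perimeter of the hexagon
\[
-3\le c_1\le3,\qquad-3\le c_2\le2,\qquad-2\le c_3\le2.
\]
By \eqref{eq:hex}, the full subquiver on these points is a cycle with $15$ arrows, with sources $\alpha_s$ and sinks $\beta_s$. On this cycle, $\theta$ is $1$ at the sources, $-1$ at the sinks and $0$ elsewhere.

Consider \eqref{eq:form} for $d=\delta$ and $g\in\{\theta,2\theta\}$. No vertex is repeated, so we may index the variables by vertices. The symmetrized factor is then a single function $S_\xi$, regular at $0$ and the same for all words. The term of a word $\mathbf a$ is the residue of $\eta_{\mathbf a}S_\xi\Omega_{\mathbf a}$, where
\[
\Omega_{\mathbf a}=\prod_au_a^{g(a)}\Big/\prod_{b\to a,\ a\text{ precedes }b}(u_b-u_a).
\]
The values of $g$ on the cycle add up to zero, so $\Omega_{\mathbf a}$ is homogeneous of degree at least $-15$. The pairing therefore depends on $\xi$ only through $S_\xi(0)$. In particular $\rho_{2\theta}(\delta)\le1$.

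Now let $g=\theta$. Choose a word in which the head of every arrow precedes its tail, and let $\xi=\eta$ be $1$ on this word and $0$ on the others. Then $S_\xi=1$. When the residue in $u_b$ is taken, the earlier variables have been set to $0$. The power of $u_b$ is then $\theta(b)$ minus the number of arrows leaving $b$, which is $-1$ for every $b$. So $\langle\xi,\eta\rangle=1$ and $\rho_\theta(\delta)=1$.

It follows that $y^\delta$ has coefficient at least $2$ in $F_\theta^2$, and at most $1$ in $F_{2\theta}$.
\end{proof}

\begin{thm}\label{thm:counter}
The class of $L(\theta)$ is not in the subring of $K(\CC)$ generated by real simple modules. Nor is it in the subring of the completed Grothendieck ring topologically generated by the $N^+_{i,j,k}(a)$, the $M^+(a)$ and the one-dimensional modules.
\end{thm}

\begin{proof}
Grade $K(\CC)$ by boundaries. By Lemma \ref{lem:indec}, no product of two or more simple classes different from $1$ has degree $\partial\theta$. So the component of degree $\partial\theta$ of the first subring is spanned by real simple classes. By Lemma \ref{lem:imag} and the linear independence of simple classes, it does not contain $\sL_\theta$.

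The modules $M^+(a)$ and $N^+_{i,j,k}(a)$ have $|g|=1$ and $|g|=2$, whereas $|\theta|=3$. By Lemma \ref{lem:indec} again, $X^\theta$ is not an $\ell$-weight of any tensor product of the proposed generators. The completion of \cite{FJMM1} is taken with respect to the degree, so the coefficient of $X^\theta t^0$ in $\chi_q$ is continuous. This coefficient vanishes on the second subring, and equals $1$ on $L(\theta)$.
\end{proof}

In a monoidal categorification, the cluster variables and frozen variables are real simple classes, and they generate the ring together with invertible objects. Theorem \ref{thm:C} follows.

\section{Concluding remarks}\label{sec:concl}

It remains to ask whether all real simple objects of $\CC$ arise from Theorem \ref{thm:monomials}. We reduce this to a question about quantum affine algebras. The first step extends a truncated character to a finite type module, in analogy with \cite{P} and \cite[Proposition 6.9]{FJMM2}.

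\begin{prop}\label{prop:inflate}
Let $g$ be supported on a finite set $S\subset\Gamma$, and assume that $F_g|_S$ is a polynomial. Let $p$ be the indicator function of the neighbours of $S$ outside $S$. Then $F_{g+jp}=F_g|_S$ for all large $j$.
\end{prop}

\begin{proof}
By locality, it suffices to show that $F_{g+jp}$ involves no $y_a$ with $a\in\Gamma\setminus S$. Suppose that it does. Realize its coefficients in a simple $\E$-module, as in Corollary \ref{cor:local}. There is then a vector $w\in V_n$ with $e[\eta_1]\cdots e[\eta_n]w\neq0$, where the $\eta_k$ are supported at points $a_k\in\Gamma$ that are not all in $S$.

Let $k$ be minimal with $a_k\notin S$. The operators $e[\eta_1]\cdots e[\eta_{k-1}]$ and $e[\eta_1]\cdots e[\eta_k]$ are non-zero on $V_{k-1}$ and $V_k$ respectively. So both words $(a_1,\dots,a_{k-1})$ and $(a_1,\dots,a_k)$ give non-zero terms in \eqref{eq:form}. The first gives $k\le1+\deg F_g|_S$.

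Consider the second word. If $a_k$ is not a neighbour of $S$, the expansion of the integrand contains no negative power of $u_k$. If it is a neighbour, all terms have total degree at least $j-j_0$, with $j_0$ independent of $j$. For large $j$ the residue vanishes in both cases, a contradiction.
\end{proof}

\begin{thm}\label{thm:reach}
The following statements are equivalent.
\begin{itemize}
\item[(a)] The class of every real simple object of $\CC$ is a cluster monomial.
\item[(b)] For every window $\Lambda$, the class of every real simple object of $\CC_\Lambda$ is a cluster monomial.
\end{itemize}
\end{thm}

Statement (b) is the type A case of a conjecture of Hernandez and Leclerc \cite{HL2}, and (a) implies \cite[Conjecture 4.22(iii)]{FJMM1}.

\begin{proof}
Assume (b), and let $L(g)$ be a real object of $\CC$. Take a window $\Lambda$ containing the support of $g$ and the indices of the variables of $F_g$. By \eqref{eq:compare}, $V(g)$ is real. So its class is $\pi_\Lambda(x)$ for a cluster monomial $x=X^{g'}\Phi(\hy)$ of $\A$, obtained by mutations in $\Lambda$. Then $g'|_\Lambda=g$ and $\Phi=F_g$. Hence $\sL_g=X^{g-g'}x$ is a Laurent monomial in the cluster of $x$, and Lemma \ref{lem:monomial} gives (a).

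Assume (a), and let $V(g)$ be a real object of $\CC_\Lambda$. Take a finite set $S\subset\Lambda$ containing the support of $g$ and the indices of the variables of $F_g|_\Lambda$. Apply Proposition \ref{prop:inflate} to $g$ and to $2g$. For large $j$, the module $L(g+jp)$ is real and of finite type, so $g+jp$ is the $g$-vector of a cluster monomial.

By the enough $g$-pairs property \cite{CL}, the restriction to $S$ of such a $g$-vector is also the restriction of the $g$-vector of a cluster monomial $x$ obtained by mutations in $S$ only. Write $x=X^{g'}\Phi(\hy)$, so that $g'|_S=g$. Theorem \ref{thm:monomials} and locality give $\Phi=F_{g'}|_S=F_g|_S=F_g|_\Lambda$. Thus $\chi_q^-(V(g))=\pi_\Lambda(X^{g-g'}x)$ is a Laurent monomial in a cluster of $\A_\Lambda$, and Lemma \ref{lem:monomial} gives (b).
\end{proof}

\end{document}
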